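\documentclass{amsart}
\usepackage[left=3cm,right=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}

\newcommand{\IA}{\mathbb{A}}
\newcommand{\IE}{\mathbb{E}}
\newcommand{\IN}{\mathbb{N}}
\newcommand{\IQ}{\mathbb{Q}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CR}{\mathcal{R}}
\newcommand{\CZ}{\mathcal{Z}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\sym}{\mathrm{sym}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\abs}{\mathrm{abs}}
\newcommand{\dd}{\,\mathrm{d}}

\title[Symmetric square $L$-functions on $\mathrm{GL}_n$]{Symmetric square $L$-functions on $\mathrm{GL}_n$: second moment and non-vanishing}
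\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
For every $n\geq 3$ we prove that $L(1/2,\pi,\sym^2)\neq 0$ for a positive proportion of the cusp forms $\pi$ on $\GL_n$ of large prime level and quadratic nebentypus. We also determine the order of magnitude of the second moment, which gives the Lindel\"of hypothesis on average. The proof factors a Poincar\'e series through the theta function on the double cover of $\GL_n$, and estimates it by equidistribution and the geometry of numbers.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Central values in the level aspect}
Two basic questions about a family of $L$-functions are how large the central values are on average and how often they vanish. Both call for an upper bound of the right order for a second moment. For symmetric square $L$-functions, to our knowledge, such a bound has not been available on any group beyond $\GL_2$. We prove one on $\GL_n$ for all $n$, in a form that allows mollification.

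Fix $n\geq 3$ and a non-empty bounded open set $\Omega\subset\{x\in\IR^n:\sum x_j=0\}$ that is invariant under permutations. Let $q\equiv 1 \bmod 4$ be a prime and $\chi$ the quadratic character modulo $q$. Let $\CB(q)$ be the set of cuspidal automorphic representations $\pi$ of $\GL_n$ over $\IQ$ with conductor $q$ and central character $\chi$, for which $\pi_\infty$ is spherical and its Langlands parameter satisfies $\Im\mu_\pi\in\Omega$.

\begin{thm}\label{thm:nonvanishing}
There is a constant $c=c(n,\Omega)>0$ such that for all sufficiently large primes $q\equiv 1\bmod 4$ we have $\#\CB(q)\asymp q^{n-1}$ and
\[
 \#\{\pi\in\CB(q): L(1/2,\pi,\sym^2)\neq 0\}\geq c\,\#\CB(q).
\]
\end{thm}

The local factors at $2$ and $\infty$ are not known to be regular at $s=1/2$. For the moment itself we therefore use the subset $\CB^*(q)$ defined by $|\Re\mu_{\pi,j}|\leq 1/5$ and $|\alpha_{\pi,j}(2)|\leq 2^{1/5}$ for all $j$, where $\alpha_{\pi,j}(p)$ are the Satake parameters. The Ramanujan conjecture predicts $\CB^*(q)=\CB(q)$, and by \cite{FL18} only $o(q^{n-1})$ forms are omitted.

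\begin{thm}\label{thm:second}
For all sufficiently large primes $q\equiv 1\bmod 4$ we have
\[
 \sum_{\pi\in\CB^*(q)}\frac{|L(1/2,\pi,\sym^2)|^2}{L(1,\pi,\Ad)}\asymp_{n,\Omega} q^{n-1}\log q .
\]
\end{thm}

Here $L(1,\pi,\Ad)$ is the residue of $L(s,\pi\times\tilde\pi)$ at $s=1$. It is $O(q^\varepsilon)$ by \cite{Li10}, so we obtain the Lindel\"of hypothesis on average.

\begin{cor}
We have $\sum_{\pi\in\CB^*(q)}|L(1/2,\pi,\sym^2)|^2\ll_\varepsilon q^{n-1+\varepsilon}$.
\end{cor}

The closest earlier results in higher rank concern the first moment for $n=3$. Blomer and Comtat \cite{BC24} evaluated it for prime level and trivial nebentypus, and deduced that each large level has a non-vanishing central value. Linn \cite{Lin26} evaluated it in the spectral aspect, and deduced non-vanishing for a proportion of about $T^{-3/2}$ of the forms with generic spectral parameter of size $T$. Both papers also give lower bounds for the even moments. For $n=2$ the second moment was bounded by Iwaniec and Michel \cite{IM01}, and a positive proportion of non-vanishing was obtained by Blomer \cite{Bl08} and Khan \cite{Kh10}.

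Our family is the $\GL_n$ analogue of the one in \cite{Bl08}. Its size $q^{n-1}$ equals the conductor of the symmetric square. In the families of \cite{BC24} and \cite{Lin26} the conductor exceeds the size by a fixed power, and our theorems do not cover them.

We use the integral representation of Patterson and Piatetski-Shapiro \cite{PPS89} and of Bump and Ginzburg \cite{BG92}; see also \cite{Ta14}. The idea of estimating a second moment of periods by Parseval's identity and equidistribution comes from \cite{Ve10,MV10}. It was developed for $\GL_n\times\GL_n$ in \cite{Bl12,Ja22,DJN26}, where the fixed factor in the period is a cusp form. Here the fixed factors are theta functions that grow in every cusp, and controlling this growth is the main difficulty.

\subsection{Main ideas and sketch}
The approximate functional equation reduces the problem to sums
\[
 \sum_{|m|\asymp X}\frac{A_\pi(m_1^2,\dots,m_{n-1}^2)}{|m|^{1/2}},\qquad |m|=m_1m_2^2\cdots m_{n-1}^{n-1},
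\]
with $X$ up to slightly more than $q^{(n-1)/2}$. Such a sum is the inner product of the newform with a Poincar\'e series $\CP$. We view $\CP$ as a function of a pair of lattices $\Lambda\subset\Lambda'$ of index $q$, and write it as a sum over vectors $v\in\Lambda'$. In $\|\CP\|^2$ the diagonal $v=\pm v'$ gives exactly the value predicted by the Sato--Tate law.

We do not expand the off-diagonal into Kloosterman sums. Instead we use the Bump--Ginzburg unfolding to write the term of $v$ as a product of a theta function of $\Lambda$ and a theta function of $\Lambda'/\IZ v$.

If $\Lambda'$ is not far out in a cusp, its sublattices $\Lambda$ equidistribute. The resulting main term vanishes by homogeneity, because our weight function removes the possible pole at $s=1$. If $\Lambda'$ is far out, we first discard the pairs on which all cusp forms are negligible. On the remaining pairs, a count of homomorphisms between lattices gives a power saving for $n\geq5$. For $n=3,4$ this count just fails in one configuration, and there we find cancellation on the double cover of $\SL_2$.

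Finally, the conjugate root number is the eigenvalue of $\mathbf U^{n-2}$ for a Hecke operator $\mathbf U$ at $q$. This operator moves a short Poincar\'e series to a region where $\CP$ is small, which disposes of the dual sum in the first moment.

\subsection{Setup and notation}
We put $Q=\log q$. The letters $C$ and $\kappa$ denote large and small positive constants that depend only on $n$ and may change from line to line. The small constant $\eta>0$ depends only on $n$ and is chosen in Section \ref{sec:mean}. Implied constants may depend on $n$, $\Omega$ and fixed test functions.

Let $G=\GL_n$, with center $Z$, upper unipotent subgroup $N$ and modular character $\delta$ of the Borel subgroup. Let $P$ be the subgroup with last row $e_n=(0,\dots,0,1)$, and $U$ its unipotent radical. Let $\psi$ denote both the standard character of $\IQ\backslash\IA$ and the associated generic character of $N(\IA)$. Let $K_0\subset\GL_n(\hat\IZ)$ consist of the $k$ with last row $\equiv(0,\dots,0,d)\bmod q$, and put $\chi(k)=\chi(d)$. Its index is $\iota\asymp q^{n-1}$. We give $[G]=\IR_{>0}G(\IQ)\backslash G(\IA)$ its probability measure.

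\subsubsection{Fourier coefficients}
For $m\in\IN^{n-1}$ put $m^2=(m_1^2,\dots,m_{n-1}^2)$ and
\[
 a(m)=\diag(m_1\cdots m_{n-1},\ m_2\cdots m_{n-1},\ \dots,\ 1)\in G(\IA_f).
\]
For $\pi\in\CB(q)$, the component $\pi_q$ is induced from characters $\xi_1,\dots,\xi_{n-1},\chi_q\xi_0$ with $\xi_j$ unramified. The numbers $\alpha_j=\xi_j(q)$ satisfy $\alpha_0\cdots\alpha_{n-1}=1$ and $|\alpha_0|=1$.

The normalized Whittaker newvector takes the value $\delta^{1/2}(a(m))A_\pi(m)$ at $a(m)$. Here $A_\pi(m)$ is multiplicative and given by Schur polynomials in the Satake parameters, which at $q$ are $\alpha_1,\dots,\alpha_{n-1},0$; see \cite{Mi14}. In particular $A_\pi(1,\dots,1,q)=\alpha_0^{-1}$.

For a finitely supported sequence $c$ on $\IN^{n-1}$ we put $c(\pi)=\sum c(m)A_\pi(m)$. We also identify $c$ with the random variable $\sum c(m)A(m)$, in which the Satake parameters are replaced by the eigenvalues of independent Haar-distributed matrices. These are taken from $\{g\in \mathrm U(n):\det g=\chi(p)\}$ for $p\ne q$, and from $\mathrm U(n-1)$ at $q$. The $A(m)$ are orthonormal, so
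\[
 \|c\|^2:=\IE|c|^2=\sum|c(m)|^2 .
\]

We call a sequence $b$ \emph{short} if $|b(m)|\leq 1$ and $b$ is supported on $m$ coprime to $2q$ with $|m|\leq q^\eta$. The sequences $\bar b$ and $bc$ are defined through the random variables. They satisfy $\bar b(\pi)=\overline{b(\pi)}$ and $(bc)(\pi)=b(\pi)c(\pi)$.

\subsubsection{The symmetric square $L$-function}
Let $L^*(s,\pi)$ be $L(s,\pi,\sym^2)$ without its Euler factor at $2$. On $\CB^*(q)$ we have $|L^*(1/2,\pi)|\asymp|L(1/2,\pi,\sym^2)|$. Littlewood's identity for Schur polynomials with even parts gives
\begin{equation}\label{eq:dirichlet}
 L^*(s,\pi)=\frac{\zeta^{(2q)}(ns)}{1-\alpha_0^2q^{-s}}\sum_{m\text{ odd}}\frac{A_\pi(m^2)}{|m|^s},
\end{equation}
where a superscript on $\zeta$ indicates omitted Euler factors.

\begin{lemma}\label{lem:FE}
For $\pi\in\CB(q)$, the function $s(1-s)L^*(s,\pi)$ is entire and of polynomial growth in vertical strips. It satisfies
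\[
 L^*(\tfrac12-u,\pi)=\epsilon_\pi q^{(n-1)u}\gamma_\pi(u)L^*(\tfrac12+u,\tilde\pi),\qquad
 \gamma_\pi(u)=\prod_{v\in\{2,\infty\}}\frac{L_v(\frac12+u,\tilde\pi,\sym^2)}{L_v(\frac12-u,\pi,\sym^2)},
\]
with $\overline{\epsilon_\pi}=A_\pi(1,\dots,1,q)^{n-2}$.
\end{lemma}
\begin{proof}
The completed $L$-function satisfies the functional equation \cite{Sh90}, has at most simple poles at $0$ and $1$ and no others \cite{Gr11}, and has finite order \cite{GL06}. The growth statement follows from the Phragm\'en--Lindel\"of principle. The ramified characters in the symmetric square at $q$ are $\chi_q\xi_0\xi_j$ for $1\le j\le n-1$. Since $\chi$ has root number $1$, the conductor is $q^{n-1}$ and $\epsilon_\pi=\prod_{j\geq1}\alpha_0\alpha_j=\alpha_0^{n-2}$.
\end{proof}

\section{Poincar\'e series}
\subsection{Lattices}
For a Euclidean lattice of rank $k$ with successive minima $a_1\geq\dots\geq a_k$ we put
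\[
 \Delta=\prod_{i<j}\frac{a_i}{a_j},\qquad \rho=\log\frac{a_1}{a_k},\qquad r(t)=\#\{i:\log a_i<t\}.
\]
We call $r$ the \emph{profile} of the lattice. We have $\log\Delta=\int r(k-r)\dd t\geq(k-1)\rho$. A basis $v_1,\dots,v_k$ is \emph{reduced} if $|v_i|\asymp a_i$ and $v_i,\dots,v_k$ span the same space as vectors realizing $a_i,\dots,a_k$. For primitive $v\in\Lambda$ we write $\Lambda/v$ for the orthogonal projection of $\Lambda$ along $v$. By reduction theory, the lattices of covolume one with minima of prescribed orders of magnitude have measure $O(\Delta^{-1})$.

To $g\in G(\IA)$ we attach
\[
 \Lambda_g=|\det g|^{-1/n}\{xg_\infty:x\in\IQ^n,\ xg_f\in\hat\IZ^n\},\qquad \Lambda_g'=q^{-1/n}\Lambda_{g\varpi_q}.
\]
Here $\varpi=\diag(1,\dots,1,q)\in G(\IQ)$ has local components $\varpi_v$. The lattice $\Lambda=\Lambda_g$ has covolume one. Given $\Lambda$, the lattice $\Lambda'=\Lambda'_g$ is uniformly distributed among the $\iota$ lattices that contain $\Lambda$ with index $q$.

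\subsection{Definition and orthogonality}
Let $\CH\subset L^2([G])$ be the space of right $\mathrm O(n)$-invariant functions that transform under $K_0$ by $\chi$. Its cuspidal part has an orthonormal basis of newforms $\varphi_\pi$, one for each cuspidal $\pi$ of conductor $q$ and central character $\chi$ that is spherical at infinity.

Fix $w_0\in C_c^\infty(Z(\IR)N(\IR)\backslash G(\IR)/\mathrm O(n),\psi)$. For a finitely supported sequence $c$ put
\[
 w_c(zu\,a(m)g_\infty k)=\iota^{1/2}\chi(z)\psi(u)\delta^{1/2}(a(m))\overline{c(m)}w_0(g_\infty)\chi(k)
\]
for $z\in Z(\IA)$, $u\in N(\IA)$, $k\in K_0$, and $w_c=0$ elsewhere. Define
\[
 F_c(g)=\sum_{\beta\in N(\IQ)\backslash P(\IQ)}w_c(\beta g),\qquad
 \CP_c(g)=\sum_{\beta\in Z(\IQ)P(\IQ)\backslash G(\IQ)}F_c(\beta g)\in\CH .
\]
The terms of $\CP_c$ are indexed by the rational lines of $\Lambda$. A line contributes only if its primitive vectors in $\Lambda'$ do not lie in $\Lambda$. In a product of two such series, the \emph{diagonal} consists of the terms in which the two lines agree.

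We write $1$ for the sequence with $1(\pi)=1$. Unfolding and the Rankin--Selberg formula for $\|\varphi_\pi\|$ give, for $\pi\in\CB(q)$,
\begin{equation}\label{eq:weight}
 \langle\varphi_\pi,\CP_c\rangle=\langle\varphi_\pi,\CP_1\rangle\, c(\pi),\qquad
 \omega(\pi):=|\langle\varphi_\pi,\CP_1\rangle|^2\asymp\frac{|\hat w_0(\mu_\pi)|^2}{q^{n-1}L(1,\pi,\Ad)} .
\end{equation}
Here $\hat w_0(\mu)$ is the integral of $\overline{w_0}$ against the completed spherical Whittaker function. That function is entire in $\mu$ and is non-zero for every $\mu$.

By the formula for unramified Whittaker functions, if $b$ is short then $w_{bc}$ is obtained from $w_c$ by a Hecke operator. Hence
\begin{equation}\label{eq:hecke}
 F_{bc}(g)=\sum_\gamma x_\gamma F_c(g\gamma),\qquad \sum_\gamma|x_\gamma|\ll q^{C\eta}.
\end{equation}
The elements $\gamma\in G(\IA_f)$ are trivial at $2$ and $q$, and $\gamma^{\pm1}$ have denominators at most $q^{C\eta}$.

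\begin{lemma}\label{lem:orth}
Let $c$ and $c'$ be supported on $|m|\leq M_1$ and $|m|\leq M_2$, and form $\CP_c$, $\CP_{c'}$ with test functions $w_0$, $w_0'$.
\begin{enumerate}[(a)]
\item The diagonal contributes $\langle w_0,w_0'\rangle\IE(\bar cc')$ to $\langle\CP_c,\CP_{c'}\rangle$.
\item If a line contributes to $\CP_c$, its primitive vectors in $\Lambda'$ have length $O(M_1^{1/n}/q)$, and the minima of $\Lambda$ satisfy $M_1^{-1}\ll a_j\ll M_1^{1/n}$.
\item If $M_1^nM_2=o(q^n)$, there are no off-diagonal terms.
\end{enumerate}
\end{lemma}
\begin{proof}
The diagonal unfolds to $\langle F_c,F_{c'}\rangle$ on $Z(\IA)P(\IQ)\backslash G(\IA)$. Integrating over the columns of $N$ from right to left shows that the Whittaker coefficient of $F_c$ is $w_c$. So this equals $\langle w_c,w_{c'}\rangle$, which is (a).

For a term with index $m$, the lattice $\Lambda$ has a basis with Gram--Schmidt lengths $y_j$ satisfying $y_j/y_{j+1}\asymp 1/m_j$, whose last vector spans the line. Thus $y_n\asymp|m|^{1/n}$ and $|m|^{-1}\ll y_j\ll y_n$. The lattice $\Lambda'$ arises by dividing the last vector by $q$. This gives (b). It also shows that all vectors of $\Lambda'$ off the line have length $\gg M_1^{-1}$. Comparing with (b) for $c'$ gives (c).
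\end{proof}

\subsection{The root number}
With $z=\diag(q,\dots,q,1)\in G(\IQ_q)$, define an operator on $\CH$ by
\[
 (\mathbf U\varphi)(g)=q^{-(n-1)/2}\sum_{u\in U(\IZ_q)/U(q\IZ_q)}\varphi(guz).
\]

\begin{lemma}\label{lem:U}
The operator $\mathbf U$ is an isometry, and $\mathbf U^{n-2}\varphi_\pi=\overline{\epsilon_\pi}\varphi_\pi$. If $(\Lambda,\Lambda')$ is in the support of $\mathbf U\varphi$, then up to scaling some pair $(\Lambda_-,\Lambda)$ is in the support of $\varphi$.
\end{lemma}
\begin{proof}
The last statement holds because $z\varpi_q$ is central. Comparing Whittaker functions at the identity gives $\mathbf U\varphi_\pi=A_\pi(1,\dots,1,q)\varphi_\pi$, so the eigenvalue follows from Lemma \ref{lem:FE}.

We have $\|\mathbf U\varphi\|^2=\sum_u\langle\varphi(\cdot\, z^{-1}uz),\varphi\rangle$. For $u\neq1$, the element $z^{-1}uz$ is $K_0$-conjugate to
\[
 \begin{pmatrix}1&1/q\\0&1\end{pmatrix}=\begin{pmatrix}1&0\\q&1\end{pmatrix}\begin{pmatrix}0&1/q\\-q&0\end{pmatrix}\begin{pmatrix}1&0\\q&1\end{pmatrix}
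\]
in the lower right corner. The middle matrix interchanges the last two diagonal entries, and $\chi$ is ramified on only one of them. So these terms vanish.
\end{proof}

\subsection{Removing the rest of the spectrum}
Let $\mathcal T$ be the tensor product of the algebra of smooth compactly supported spherical functions on $G(\IR)/Z(\IR)$ and the spherical Hecke algebra at $2$. Each $T\in\mathcal T$ acts on $\CH$ by a function $\hat T$ of the parameters $(\mu,\alpha)$ at $\infty$ and $2$.

By the Whittaker--Plancherel theorem \cite[Chapter 15]{Wa92}, the spectral measure of $w_0$ is $|\hat w_0(\mu)|^2$ times a density on $\Re\mu=0$ that is positive almost everywhere. Let $\nu$ be its product with the measure of the random model at $2$. We let $q\to\infty$ with $\chi(2)$ fixed.

\begin{lemma}\label{lem:spectrum}
Let $h$ be a bounded function of $(\mu,\alpha)$ that is continuous $\nu$-almost everywhere, and let $\varepsilon>0$. There is $T\in\mathcal T$ with $\|h-\hat T\|_{L^2(\nu)}\leq\varepsilon$ such that, for large $q$ and all short $c$,
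\[
 \Big\|\sum_{\pi\text{ cuspidal}}h(\pi)\langle\CP_c,\varphi_\pi\rangle\varphi_\pi-T\CP_c\Big\|\leq2\varepsilon\|c\| .
\]
\end{lemma}
\begin{proof}
For fixed $T$, the function $T\CP_c$ is a finite sum of Poincar\'e series, in which $w_0$ is changed and $c$ is multiplied by a fixed polynomial at $2$. Lemma \ref{lem:orth} gives $\langle T\CP_c,\CP_c\rangle=\|c\|^2\int\hat T\dd\nu$ for large $q$, and the same for the identity operator. By the Stone--Weierstrass theorem, the spectral measures of $\CP_c/\|c\|$ converge weakly to $\nu$, uniformly in $c$. It remains to show that the non-cuspidal part of $\CP_c$ has norm $o(\|c\|)$.

A representation in the non-cuspidal spectrum of $\CH$ is a subquotient of one induced from at least two cuspidal representations. Their central characters have the form $|\cdot|^s$ or $\chi|\cdot|^s$. Hence
\[
 \prod_{j\in J}\alpha_j(2)=\pm2^{\pm\sum_{i\in I}\mu_i}
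\]
for some non-empty proper subsets $I,J$ of $\{1,\dots,n\}$. These conditions define a closed $\nu$-null set, and its mass tends to zero by weak convergence.
\end{proof}

\section{Analytic preliminaries}
\subsection{Projectors on the mirabolic subgroup}
The next lemma is a version of the basic property of Kirillov models. Let $F$ be $\IR$ or $\IQ_2$. We call a function on $P(F)$ \emph{degenerate} if, for some $2\leq j\leq n$, it transforms on the left by $\psi$ under the columns $j+1,\dots,n$ of $N(F)$ and is invariant under column $j$.

\begin{lemma}\label{lem:projector}
Let $k(h,h')$ be a smooth kernel on $P(F)^2$ that transforms under $N(F)^2$ by $\psi\otimes\bar\psi$ and has compact support modulo $N(F)^2$. There is a Schwartz function $\Phi$ on $P(F)$, supported in a compact range of determinants, such that for continuous $W$ of moderate growth
\[
 \int_{P(F)}\Phi(h')W(hh')\dd h'=
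 \begin{cases}\int_{N(F)\backslash P(F)}k(h,h')W(h')\dd h'&\text{if $W$ transforms by $\psi$ under $N(F)$},\\ 0&\text{if $W$ is degenerate.}\end{cases}
\]
\end{lemma}
\begin{proof}
We construct $\Phi$ by induction on $n$, linearly and continuously in $k$. The case $n=1$ is trivial. Write $P=U\rtimes\GL_{n-1}$, and let $P'$ be the mirabolic subgroup of $\GL_{n-1}$. After a partition of unity, the last rows $y,y'$ of $h,h'\in\GL_{n-1}$ lie in small subsets of $F^{n-1}\setminus\{0\}$ with smooth sections $s,s'$.

Apply the induction hypothesis to the kernel $k(ps(y),p's'(y'))$ on $P'\times P'$, including the Jacobian, to get $\Phi_{y,y'}$. For $h=ps(y)$ consider
\[
 \iint\Phi_{y,y'}(p')W(pp's'(y'))\dd p'\dd y'=\int_{\GL_{n-1}}\Xi(y,g)W(hg)\dd g ,
\]
where we substituted $g=s(y)^{-1}p's'(y')$. The function $\Xi$ is a Schwartz function with compact support in $y\neq0$. Define $\Phi$ by
\[
 \int_U\Phi(ug)\psi(y\cdot u)\dd u=\Xi(y,g).
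\]
If $W$ transforms by $\psi$ under $U$, then $W(hug)=\psi(y\cdot u)W(hg)$. So convolution with $\Phi$ gives the double integral above, and the induction hypothesis applies. If $W$ is $U$-invariant, the $u$-integral gives $\Xi(0,g)=0$.
\end{proof}

\subsection{Equidistribution}
Put $K_q=\GL_n(\IZ_q)$.

\begin{lemma}\label{lem:heckepoints}
Let $\phi$ be a smooth function on $[G]$ that is invariant under a principal congruence subgroup of level $H$ coprime to $q$. Suppose that $\phi$ and its derivatives are $O(\Delta^{1/2})$. Then there are $c_\xi\ll1$, indexed by the Dirichlet characters $\xi$ modulo $H$, such that
\[
 \int_{K_q}\phi(gk\varpi_q^{-1})\dd k=\sum_\xi c_\xi\,\xi(\det g)+O\big((He^{\rho(\Lambda_g)})^Cq^{-\kappa}\big).
\]
Moreover $\int_{K_q}\Delta(\Lambda_{gk\varpi_q^{-1}})^{3/4}\dd k\ll e^{C\rho(\Lambda_g)}$.
\end{lemma}
\begin{proof}
The averaging operator preserves integrals and commutes with $G(\IR)$. The function $\Delta$ changes by bounded factors under bounded right translations. So for $H_1\geq1$ the average of $\Delta^{3/4}1_{\Delta\geq H_1}$ is
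\[
 \ll e^{C\rho}\int_{\Delta\gg H_1}\Delta^{3/4}\ll e^{C\rho}H_1^{-1/8}.
\]
This proves the second claim, and allows us to cut off $\phi$ smoothly at $\Delta\asymp H_1$.

On the orthogonal complement of the functions of the determinant, the operator has $L^2$-norm $O(q^{-\kappa})$; see \cite{COU01}. We apply this to the derivatives of the truncated function, use Sobolev's inequality, and take for $H_1$ a small power of $q$.
\end{proof}

A function on a double cover is \emph{genuine} if the non-trivial element of the kernel acts on it by $-1$. Let $N_2$ be the upper unipotent subgroup of $\SL_2$.

\begin{lemma}\label{lem:horocycle}
Let $\phi$ be a smooth genuine function of fixed level on $N_2(\IA)\backslash\widetilde{\SL}_2(\IA)$, whose derivatives of order at most $C$ are bounded by $1$. Suppose that on its support the last row is primitive at all finite places and has length $\asymp e^\sigma\geq1$ at infinity. Then for $x\in\widetilde{\SL}_2(\IR)$ we have
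\[
 \sum_{\beta\in N_2(\IQ)\backslash\SL_2(\IQ)}\phi(\beta x)\ll e^{(2-\kappa)\sigma}\|x\|^C .
\]
\end{lemma}
\begin{proof}
By strong approximation the sum is a function on $\Gamma\backslash\widetilde{\SL}_2(\IR)$ for a fixed lattice $\Gamma$. Pair it with a compactly supported genuine test function and unfold. We obtain an integral over a set of volume $O(e^{2\sigma})$ of averages of the test function over closed horocycles of length $\asymp e^{2\sigma}$.

A genuine function has mean zero, and the quotient has a spectral gap. By the effective equidistribution of closed horocycles, these averages are $O(e^{-\kappa\sigma})$ times a Sobolev norm of the test function. The same applies to the derivatives of the sum. Using a parametrix, the value at $x$ is a finite sum of such pairings, with test functions of Sobolev norm $O(\|x\|^C)$.
\end{proof}

\section{The theta function}
\subsection{Known properties}
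Let $\widetilde G(\IA)$ be the untwisted double cover of Kazhdan and Patterson \cite{KP84}; see \cite[Section 1]{Ta14}. It splits over $G(\IQ)$, $N(\IA)$, and $\GL_n(\IZ_p)$ for odd $p$. The commutator of two elements in different blocks of a Levi subgroup is the Hilbert symbol of their determinants.

Let $\Theta$ be the space of smooth vectors in the exceptional representation attached to the trivial character. It consists of genuine square-integrable residues of Borel Eisenstein series. It is irreducible, invariant under $\IR_{>0}$, and unramified at all odd primes. We use the following facts from \cite{KP84,BG92}; see also \cite{Ka01,Ca19}.

\begin{enumerate}[(i)]
\item The constant term of $\theta\in\Theta$ along a standard parabolic subgroup transforms under the positive real center of the Levi subgroup by the fourth root of the modular character.
\item For a set $I$ of simple roots, let $\theta_I$ be the Fourier coefficient along $N$ for a character that is $\psi^{\pm1}$ on the roots in $I$ and trivial on the other simple roots. It vanishes for all $\theta$ if and only if $I$ contains two adjacent roots.
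\item Let $p$ be odd, $\theta$ spherical at $p$, $g_p=1$, and $a=\diag(p^{k_1},\dots,p^{k_n})\in G(\IQ_p)$. Then $\theta_I(ag)=0$ unless $k_i-k_{i+1}$ is even and non-negative for all $i\in I$. If this holds and all $k_i$ are even, then $\theta_I(ag)=\vartheta(a)\theta_I(g)$, where $\vartheta$ does not depend on $I$ or on the signs, and $|\vartheta|=\delta^{1/4}$.
\end{enumerate}

Property (iii) needs no uniqueness of the functional $\theta_I$. Indeed, $\theta_I$ factors through the Jacquet module for the Levi subgroup with $\GL_2$-blocks at $I$. This module is again exceptional, so the elements of square determinant in each block act through even Weil representations, and (iii) is the formula for their Whittaker functions.

From now on all vectors are spherical at the odd primes and have bounded level at $2$. We allow implied constants to depend linearly on a Sobolev norm of each vector. Let $\theta_U$ be the constant term along $U$. Property (i) and the approximation of automorphic functions by their constant terms \cite[I.2]{MW95} give
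\begin{equation}\label{eq:thetabound}
 \theta(g)\ll\Delta(\Lambda_g)^{1/4},\qquad \theta_U(g)\ll|v|^{-n/4}\Delta(\Lambda_g/v)^{1/4}.
\end{equation}
In the second bound $e_ng_f$ is assumed primitive in $\hat\IZ^n$, and $v=e_ng_\infty|\det g|^{-1/n}$ is the corresponding primitive vector of $\Lambda_g$.

\subsection{Factoring the Poincar\'e series}
A \emph{section of scale $Y$} is a function
\[
 f(g)=\theta'_U(g)|v|^{-n/4}\Psi(v/Y,e_ng_2)\quad\text{if $e_ng_f$ is primitive},\qquad f(g)=0\quad\text{otherwise}.
\]
Here $\theta'\in\Theta$, and $\Psi$ is a smooth function on $(\IR^n\setminus\{0\})\times\IZ_2^n$ of bounded level, supported in a fixed compact set. Implied constants may also depend linearly on a $C^k$-norm of $\Psi$. We call $f$ \emph{balanced} if
\begin{equation}\label{eq:balanced}
 \int_0^\infty\Psi(yv,x)\,y^{n/4}\frac{\dd y}{y}=0\qquad\text{for all }v,x .
\end{equation}

For $V\in C_c^\infty(\IR_{>0})$ put $\tilde V(u)=\int V(x)x^u\dd x/x$ and
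\[
 D_X=\sum_{m\text{ odd}}\frac{A(m^2)}{|m|^{1/2}}V\Big(\frac{|m|}{X}\Big).
\]

\begin{lemma}\label{lem:factor}
There is a real $V$ with $\tilde V(0)=1$ and $\tilde V(1/2)=0$ that has the following property. Let $X\gg1$ and $Y=(X^2/q^{n-1})^{1/n}$. For $g\in Z(\IA)P(\IA)\mathrm O(n)K_0$ we have
\[
 F_{D_X}(g)=\chi(\det g)\int\theta_j(g)\sum_{z\in Z(\IQ)}\overline{f_j(zg\varpi_q)}\dd j .
\]
Here $\theta_j\in\Theta$, and the $f_j$ are balanced sections of scale $Y$. Every product of Sobolev norms of $\theta_j$, $\theta_j'$ and $\Psi_j$ has integral $O(1)$ over the parameter $j$, uniformly in $q$ and $X$.
\end{lemma}

We fix this $V$ for the rest of the paper. Note that $F_{D_X}$ vanishes outside the set in the lemma.

\begin{proof}
\emph{The identity on $P(\IA)$.} Let $I=\{n-1,n-3,\dots\}$ and $J=\{n-2,n-4,\dots\}$. By (ii) and Fourier expansion, a coefficient of a theta function along the columns $j,\dots,n$ that is non-trivial on column $j$ is invariant under column $j-1$. Integrating over the columns from right to left, we find that the Whittaker coefficient of $\theta\overline{\theta'_U}$ is $W=\theta_I\overline{\theta'_J}$. This is the unfolding of \cite{BG92}.

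By (iii), for odd $m$ and $h\in P(\IR\times\IQ_2)$,
\[
 W(a(m^2)h)=\delta^{1/2}(a(m^2))W(h),
\]
and $W$ vanishes on the other double cosets at the odd primes. We may choose $\theta,\theta'$ with $W(1)\neq0$. Indeed, $\theta_I$ is non-zero somewhere by (ii) and irreducibility. Property (iii) and invariance under the rational diagonal matrices that fix the character allow us to move this point into $\widetilde G(\IR\times\IQ_2)$, and then we translate $\theta$. The same applies to $\theta'_J$.

Take a real $V_0\in C_c^\infty(\IR_{>0})$ with $\tilde V_0(1/2)=0\neq\tilde V_0(0)$, and put
\[
 \phi(h)=\theta(h)\overline{\theta'_U(h)}\,|\det h|^{1/4}V_0(|\det h|^{-1/2}/X),\qquad h\in P(\IQ)\backslash P(\IA).
\]
Apply Lemma \ref{lem:projector} at $\infty$ with the kernel $w_0(h)\overline{W(h')}k_0(h')$, where $k_0\geq0$ is a bump function on $N(\IR)\backslash P(\IR)$ around $1$. Apply it at $2$ with the kernel that averages over a small neighborhood of $h'=1$ and multiplies by the component of $w_1$ at $2$.

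The resulting convolution $\int\Phi(h')\phi(hh')\dd h'$ has no degenerate Fourier coefficients, so it is the sum of its Whittaker expansion. Its Whittaker coefficient is $\iota^{-1/2}w_{D_X}$, where
\[
 V(x)=\int_{N(\IR)\backslash P(\IR)}|W(h')|^2k_0(h')|\det h'|^{1/4}V_0(x|\det h'|^{-1/2})\dd h' .
\]
This $V$ is real, and $\tilde V(1/2)=0\ne\tilde V(0)$. We rescale $V_0$ to get $\tilde V(0)=1$. We have shown
\begin{equation}\label{eq:onP}
 F_{D_X}(h)=\iota^{1/2}\int_{P(\IR\times\IQ_2)}\Phi(h')\phi(hh')\dd h',\qquad h\in P(\IA).
\end{equation}

\emph{Extension to $G(\IA)$.} The commutator of $\varpi$ with $h\in\GL_{n-1}(\IA)$ is the global Hilbert symbol $(q,\det h)=\chi(\det h)$. The function $\theta'_U$ is left invariant under $\varpi$, and $\varpi_\infty$ acts according to (i). So for $h\in P(\IA)$ and any $\theta'$,
\[
 \theta'_U(h)=\pm\chi(\det h)q^{-(n-1)/4}(\varpi_2\theta')_U(h\varpi_q),
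\]
with a constant sign. We apply this to the right translates $h'\theta'$ in \eqref{eq:onP}.

Under the $q$-component of $K_0$, the function $\chi(\det g)\theta(g)\overline{\theta'_U(g\varpi_q)}$ transforms by a quadratic character. The commutator formula on diagonal matrices shows that this character is $\chi$, as it is for $F_{D_X}$.

Modulo $\IR_{>0}Z(\IQ)$ we may write $g=hk$ with $k\in\mathrm O(n)K_0$. Then $q^{-1}g\varpi_q$ has primitive last row, and its vector $v$ satisfies
\[
 |\det h|^{1/4}=q^{-(n-1)/4}|v|^{-n/4},\qquad |\det h|^{-1/2}/X=(|v|/Y)^{n/2}.
\]
The powers of $q$ combine to $\iota^{1/2}q^{-(n-1)/2}\asymp1$. We obtain the required formula with the vectors $k_S^{-1}h'\theta$ and $k_S^{-1}\varpi_2h'\theta'$, where $k_S=k_\infty k_2$.

It remains to remove the dependence of these vectors on $g$. After a partition of unity we can choose $k_S$ as a smooth function of its last row, and expand both vectors in Fourier series in that row. The series converge rapidly in all Sobolev norms, and $\Phi$ decays rapidly. The radial part of each $\Psi_j$ is a bounded dilate of $V_0(|v|^{n/2})$, so \eqref{eq:balanced} follows from $\tilde V_0(1/2)=0$.
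\end{proof}

\section{Approximate functional equation}
Put $X_0=q^{(n-1)/2+\eta}$. For a smooth function $\upsilon$ that vanishes on $[\frac{n-1}2+\eta,\infty)$ we write
\[
 D[\upsilon]=\int_0^\infty\upsilon\Big(\frac{\log X}{Q}\Big)D_X\frac{\dd X}{X}.
\]
Only $X\gg1$ contributes. Smoothing on this logarithmic scale allows us to mollify the two halves of the functional equation separately. Fix a real smooth $\upsilon_0$ with $\upsilon_0(x)+\upsilon_0(n-1-x)=1$ that vanishes for $x\geq(n-1+\eta)/2$.

\begin{thm}\label{thm:afe}
For $\pi\in\CB^*(q)$ we have
\[
 L^*(1/2,\pi)=\zeta^{(2)}(n/2)\Big(D[\upsilon_0](\pi)+\epsilon_\pi\gamma_\pi(0)\overline{D[\upsilon_0](\pi)}\Big)+O(\mathcal E(\pi)),
\]
where
\[
 \mathcal E(\pi)=\frac1Q\sum_{j=0}^3|D[\upsilon_0^{(j)}](\pi)|+\frac1{Q^4}\int_0^{X_0}|D_X(\pi)|\frac{\dd X}{X}+q^{-n}.
\]
\end{thm}
\begin{proof}
For $\Re u>0$, the Mellin transform of $\upsilon_0(\log X/Q)$ is $\Upsilon(u)q^{(n-1)u/2}/u$, where $\Upsilon$ is even and entire with $\Upsilon(0)=1$. Consider
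\[
 \int_{(2)}L^*(\tfrac12+u,\pi)\tilde V(u)\tilde V(-u)\Upsilon(u)q^{(n-1)u/2}\frac{\dd u}{2\pi iu}.
\]
The possible poles at $u=\pm1/2$ are cancelled by the zero of $\tilde V$. We shift to $\Re u=-2$ and apply Lemma \ref{lem:FE} and \eqref{eq:dirichlet}. This gives
\[
 L^*(1/2,\pi)=\int\big(\upsilon_+(X)D_X(\pi)+\epsilon_\pi\upsilon_-(X)\overline{D_X(\pi)}\big)\frac{\dd X}{X},\qquad
 \upsilon_\pm(X)=\int\upsilon_0\Big(\frac{\log (X/x)}{Q}\Big)k_\pm(x)\frac{\dd x}{x},
\]
where
\[
 \tilde k_+(u)=\frac{\tilde V(-u)\zeta^{(2q)}(\frac n2+nu)}{1-\alpha_0^2q^{-1/2-u}},\qquad
 \tilde k_-(u)=\frac{\tilde V(-u)\zeta^{(2q)}(\frac n2+nu)\gamma_\pi(u)}{1-\alpha_0^{-2}q^{-1/2-u}} .
\]
For $\pi\in\CB^*(q)$ these functions are holomorphic in $\Re u\geq-1/20$ and decay rapidly on vertical lines, uniformly in $\pi$ and $q$. Hence $k_\pm(x)\ll_B\min(x^{1/20},x^{-B})$, and the range $X>X_0$ is negligible.

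For $X\leq X_0$ we expand $\upsilon_0$ around $\log X/Q$ by Taylor's formula, with error $O(|\log x|^4/Q^4)$. Finally, $\tilde k_+(0)$ and $\tilde k_-(0)/\gamma_\pi(0)$ both equal $\zeta^{(2)}(n/2)+O(q^{-1/2})$, and $|\gamma_\pi(0)|=1$.
\end{proof}

\section{Key lemmata on lattices}
Integrals of profiles in this section are taken with respect to $t\in\IR$.

\begin{lemma}\label{lem:count}
Let $\Lambda$ have rank $n$ and profile $r$. Let $l_1\geq\dots\geq l_{n-1}>0$ have profile $s$. The number of primitive $v\in\Lambda$ for which $\Lambda/v$ has minima $\asymp l_j$ is
\[
 \ll\exp\int s(s+1-r).
\]
\end{lemma}
\begin{proof}
In reduced bases, the projection $\Lambda\to\Lambda/v$ is an integer matrix with entries $O(a_i/l_j)$, and this matrix determines $\pm v$. The number of such matrices is
\[
 \ll\prod_{i,j}\max(1,a_i/l_j)=\exp\int s(n-r).
\]
For $j<j'$ we may add up to $l_j/l_{j'}$ times the $j'$-th basis vector of $\Lambda/v$ to the $j$-th. The basis stays reduced, so the bounds for the entries persist. Hence each $v$ gives $\gg\exp\int s(n-1-s)$ different matrices.
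\end{proof}

Let $\Lambda\subset\Lambda'$ be a pair of index $q$, with profiles $r\leq r'$. We call it \emph{separated} if $r=r'=j$ on an interval of length $3\eta Q$, for some $1\leq j\leq n-1$.

\begin{lemma}\label{lem:separated}
Let $\varphi$ be a linear combination of the $\varphi_\pi$ with $\pi\in\CB(q)$. On separated pairs with $\rho(\Lambda)\ll Q$ we have $\varphi\ll_Bq^{-B}\|\varphi\|$ for every $B$.
\end{lemma}
\begin{proof}
The vectors realizing the $j$ smallest minima span the same subspace $S$ for both lattices. Consider $\varphi$ along the unipotent group of maps $1+u$ with $u\in\mathrm{Hom}(\IR^n/S,S)$. It is periodic under $\mathrm{Hom}(\Lambda'/(\Lambda'\cap S),\Lambda\cap S)$, because these maps preserve both lattices and act trivially on $\Lambda'/\Lambda$. This period lattice has a fundamental domain of diameter $O(q^{-3\eta})$.

By cuspidality, $\varphi$ has mean zero on this domain. Repeated integration by parts in its Fourier expansion saves $q^{-3\eta}$ at each step. The spectral parameters are bounded, so by Sobolev's inequality each derivative of $\varphi$ is $O(q^{O(1)}\|\varphi\|)$, with an exponent independent of its order.
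\end{proof}

\begin{lemma}\label{lem:pairs}
Non-separated pairs satisfy $\rho(\Lambda')\leq(1+C\eta)Q$. They fall into $O(Q^{2n})$ classes according to the dyadic sizes of the minima of $\Lambda$ and $\Lambda'$. For each class,
\[
 \int_{\mathrm{class}}\Delta(\Lambda)^{1/2}\Delta(\Lambda')^{1/2}e^{(n-1)\rho(\Lambda')/2}\ll q^{C\eta}.
\]
\end{lemma}
\begin{proof}
Put $d=r'-r$, so that $\int d=Q+O(1)$. On $(\log a_n',\log a_1)$ we have $r'\geq1$ and $r\leq n-1$. Hence $d\geq1$ there, outside a set of measure $O(\eta Q)$. So this interval has length at most $(1+C\eta)Q$, which gives the first two claims.

Let $v'_j$ be the last vector of a reduced basis of $\Lambda'$ that is not in $\Lambda$. Then $r=r'$ on $(\log a_n',\log a_j')$ outside a set of bounded measure, so this interval has length $O(\eta Q)$. The vector $v=qv_j'$ is primitive in $\Lambda$ and determines $\Lambda'$. The lattice $\Lambda/v=\Lambda'/v_j'$ has minima $\asymp a_i'$ for $i\neq j$. By Lemma \ref{lem:count}, each $\Lambda$ admits $\ll q^{C\eta}\exp\int(r'-1)d$ lattices $\Lambda'$ in the class.

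The measure of the class is at most this number times $O(\iota^{-1}\Delta(\Lambda)^{-1})$. Up to $O(\eta Q)$, the logarithm of $\int\Delta(\Lambda)^{1/2}\Delta(\Lambda')^{1/2}$ is therefore at most
\[
 \int\Big((r'-1)d-(n-1)d+\tfrac12r'(n-r')-\tfrac12r(n-r)\Big)=-\frac12\int d(n-d).
\]
The integrand $d(n-d)$ is non-negative. On $(\log a_n',\log a_1')$ we have $d\leq n-1$, so it is at least $n-1$ there, outside a set of measure $O(\eta Q)$.
\end{proof}

For a section $f$ of scale $Y$, not necessarily balanced, put
\[
 E(g)=\sum_{\beta\in P(\IQ)\backslash G(\IQ)}f(\beta g),\qquad E^\abs(g)=\sum_\beta|f(\beta g)|,\qquad E^{\max}(g)=\max_\beta|f(\beta g)|.
\]
The terms are indexed by primitive vectors $v\in\Lambda_g$ with $|v|\asymp Y$. Fix $\tau=\log Y+O(1)$ such that $|v|<e^\tau$ for all of them. In the next lemma $a_i,r,\Delta,\rho$ refer to $\Lambda_g$, and we put
\[
 k=r(\tau),\qquad \mathbf B=(1+Y)^C\Delta^{1/4}e^{(n-1)\rho/4}.
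\]
For $k=0$ the sums are empty. With a small constant $\kappa_0>0$, we call $g$ \emph{critical} if
\[
 n\in\{3,4\},\qquad k=2,\qquad|\tau|\leq\kappa_0\rho,\qquad\log(a_{n-1}/a_n)\leq\kappa_0\rho .
\]

\begin{lemma}\label{lem:E}
\begin{enumerate}[(a)]
\item We always have $E^\abs\ll_\varepsilon \mathbf Be^{\varepsilon\rho}$.
\item If $k=1$, then $E^\abs\ll \mathbf B(a_{n-1}/a_1)^{1/4}$, and $E^\abs=0$ unless $a_n\asymp Y$.
\item If $k\geq2$ and $g$ is not critical, then $E^\abs\ll \mathbf Be^{-\kappa\rho}$.
\item If $g$ is critical, then $\tau-\log a_{n-1}\gg\rho$ for large $\rho$, and $|E|+E^{\max}\ll \mathbf Be^{-\kappa\rho}$. For $\rho\leq2Q$, this bound persists if we omit from $E$ all $v$ in a given sublattice of index $q$.
\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{eq:thetabound}, the term of $v$ is $O(Y^{-n/2}\Delta(\Lambda_g/v)^{1/4})$. If $k=1$, then $v=\pm v_n$, and the term is
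\[
 \ll\Delta^{1/4}a_n^{-n/4}\asymp\Delta^{1/4}\prod_i(a_i/a_n)^{1/4}.
\]
This gives (b). If $k=n$, then $\rho\leq n\tau+O(1)$ and all claims are trivial. So let $2\leq k\leq n-1$. Put $\lambda_i=\log a_i$ and $R(t)=\int_{-\infty}^tr$. Since the covolume is one,
\begin{equation}\label{eq:balance}
 \int_t^\infty(n-r)=R(t)-nt+O(1).
\end{equation}
We omit bounded terms from now on.

\textbf{The absolute bound.} Sort the vectors $v$ by the index $i$ of their first non-zero coordinate in a reduced basis, and put $J=n-i+1\leq k$. Then $\Lambda_g/v$ has minima $\asymp l_j$, with $l_j=a_j$ for $j<i$ and $l_j\leq a_{j+1}$ for $j\geq i$. We also sort by the dyadic sizes of the $l_j$, which gives $O((1+\rho+|\tau|)^n)$ classes.

Let $s$ be the profile of a class, and put $d=s-r$. For $t>\lambda_i$ we have $d=-1$. For $t<\lambda_i$ we have $d\geq0$ and $r+d+1\leq J$. Comparing covolumes gives $\int_{-\infty}^{\lambda_i}d=\tau-\lambda_i$. By Lemma \ref{lem:count}, the class contributes at most
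\[
 \Delta^{1/4}\exp\Big(-\frac{n\tau}2+\int\Big(s(s+1-r)+\tfrac14s(n-1-s)-\tfrac14r(n-r)\Big)\Big).
\]
For $t>\lambda_i$ the integrand is $-(n-r)/4$. For $t<\lambda_i$ it is
\[
 \tfrac14d(n-r)+\tfrac34(r+d)(d+1)\leq\tfrac14(n+3J)d+\tfrac34r .
\]
By \eqref{eq:balance} and the inequality $R(\tau)\geq R(\lambda_i)+J(\tau-\lambda_i)$, the exponent is at most
\[
 -\frac{n\tau}4+\frac12R(\lambda_i)+\frac34J(\tau-\lambda_i)\leq-\frac{n\tau}4+\frac34R(\tau)-\frac14R(\lambda_i).
\]
If $J\geq2$, then $R(\lambda_i)\geq\lambda_{n-1}-\lambda_n$. If $J=1$, then $a_n\asymp Y$, so $\lambda_{n-1}-\lambda_n$ is bounded. Moreover \eqref{eq:balance} gives
\begin{equation}\label{eq:rho}
 \frac{R(\tau)}{k}+\frac{R(\tau)-n\tau}{n-k}\leq\rho\leq2R(\tau)-n\tau .
\end{equation}
By the first inequality, each class contributes at most
\begin{equation}\label{eq:class}
 \Delta^{1/4}e^{(n-1)\rho/4}\exp\Big(-b_kR(\tau)+\frac{n(k-1)}{4(n-k)}\tau-\frac{\lambda_{n-1}-\lambda_n}{4}\Big),\qquad b_k=\frac{n(n-1)}{4k(n-k)}-\frac34 .
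\end{equation}
We have $b_k>0$, except that $b_2=0$ for $n=3$ and $n=4$. This proves (a). If $b_k>0$, then (c) follows from the second inequality in \eqref{eq:rho}. If $b_k=0$, it follows from the last two terms in the exponent, the case $\tau>\kappa_0\rho$ being absorbed by $(1+Y)^C$.

\textbf{The critical case.} Put $\sigma=R(\tau)/2=\tau-(\lambda_{n-1}+\lambda_n)/2$. By \eqref{eq:rho} we have $\sigma\geq\rho/5$, which gives the first claim of (d). All $v$ lie in the plane spanned by $v_{n-1}$ and $v_n$, and $\Lambda_g/v$ has minima $\asymp(a_1,\dots,a_{n-2},e^{\tau-2\sigma})$. For this class the bound of Lemma \ref{lem:count} is $e^{2\sigma}$. So \eqref{eq:class} shows that each term is $O(\mathbf Be^{-2\sigma})$, which bounds $E^{\max}$.

The last two minima of $\Lambda_g/v$ differ by a factor $\gg e^{2\sigma}$. Up to an error smaller than any power of $e^{-\rho}$, we can therefore replace $\theta'_U$ by the constant term along the parabolic subgroup of type $(n-2,1,1)$. Call the resulting function $f^\natural$.

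Choose a representative $g=uxak_1$. Here $u$ is in the unipotent radical of type $(n-2,2)$, the element $x$ is in the lower right $\SL_2(\IR)$ with $\|x\|\ll e^{\kappa_0\rho}$, the element $a$ commutes with this block, and $k_1\in\mathrm O(n)\GL_n(\hat\IZ)$. Then $E(g)$ becomes the sum in Lemma \ref{lem:horocycle} for the function $x\mapsto f^\natural(xak_1)$, whose derivatives are $O(\mathbf Be^{-2\sigma})$. Hence $E\ll \mathbf Be^{-\kappa\sigma+C\kappa_0\rho}$, with constants $\kappa,C$ from Lemma \ref{lem:horocycle}. This suffices if $\kappa_0$ is small.

A sublattice of index $q$ either contains all lattice points of the plane, in which case nothing is left of $E$, or contains $O(1+e^{2\sigma}/q)$ of the primitive vectors $v$. This gives the last claim.
\end{proof}

\section{The mean value inequality}\label{sec:mean}
Let $\eta_1>0$ be a small constant, with $\eta$ much smaller than $\eta_1$. We define two sets of pairs $(\Lambda,\Lambda')$.
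\begin{itemize}
\item $\CR$ consists of the pairs that are non-separated or satisfy $\rho(\Lambda')\leq\eta_1Q$.
\item $\CZ$ consists of the pairs for which $\Lambda$ contains a non-zero vector of length at most $q^{-1/(2n)}$, after rescaling so that $\Lambda'$ has covolume one.
\end{itemize}
By a \emph{long sum} we mean an integral $D$ of the $D_X$ over $1\ll X\leq X_0$, against a measure of total variation $O(Q)$.

\begin{prop}\label{prop:main}
For suitable $\eta,\eta_1$, every long sum $D$ and every short $b$, we have
\[
 \int_\CR|\CP_{bD}|^2\leq\|w_0\|^2\|bD\|^2+O(q^{-\eta}),\qquad\int_{\CR\cap\CZ}|\CP_{bD}|^2\ll q^{-\eta}.
\]
\end{prop}

On the support of $\CP_{bD}$ we have $\rho(\Lambda)\ll Q$. By Lemma \ref{lem:separated}, we may replace $\CP_{bD}$ by $1_\CR\CP_{bD}$ in inner products with forms from $\CB(q)$, with a negligible error. So the proposition and Bessel's inequality imply
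\begin{equation}\label{eq:largesieve}
 \sum_{\pi\in\CB(q)}\omega(\pi)|b(\pi)D(\pi)|^2\ll1+\|bD\|^2 .
\end{equation}

The rest of this section proves the proposition. We write $A\preccurlyeq B$ for $A\ll q^{C\eta}B$. All scales $Y$ that occur satisfy $q^{-(n-1)/n}\ll Y\preccurlyeq1$.

\subsection{The diagonal}
The diagonal of $|\CP_{bD}|^2$ is non-negative. We extend its integral from $\CR$ to $[G]$ and get $\|w_0\|^2\|bD\|^2$ by Lemma \ref{lem:orth}(a).

By \eqref{eq:hecke} and Lemma \ref{lem:factor}, the off-diagonal is a superposition of total mass $\preccurlyeq1$ of functions $\phi(g)S^\flat(g\varpi_q)$. Here
\[
 \phi(g)=\theta_1(g\gamma_1)\overline{\theta_2(g\gamma_2)},\qquad
 S(g)=\sum_{\beta_1,\beta_2}\overline{f_1(\beta_1g\gamma_1)}f_2(\beta_2g\gamma_2).
\]
The $f_i$ are balanced sections of scales $Y_i$, and the sum is over $\beta_i\in P(\IQ)\backslash G(\IQ)$ with linearly independent last rows. The symbol $\flat$ means that the vectors in the sublattices of index $q$ given by $\Lambda$ are omitted.

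Translation by $\gamma_i$ changes all minima by factors $q^{O(\eta)}$. In particular, $\phi$ and its derivatives are $\preccurlyeq\Delta(\Lambda)^{1/2}$. We claim that
\begin{equation}\label{eq:S}
 S(g)\preccurlyeq\Delta(\Lambda_g)^{1/2}e^{(\frac{n-1}2-\kappa)\rho(\Lambda_g)},
\end{equation}
and that the same holds for $S^\flat$ if $\rho\leq\frac32Q$.

By symmetry let $Y_1\geq Y_2$. Subtracting the terms with equal lines gives
\[
 |S|\leq(|E_1|+2E_1^{\max})E_2^\abs .
\]
We bound $E_2^\abs$ by Lemma \ref{lem:E}(a). If $k\geq2$ for $E_1$, we use parts (c) and (d). If $k=1$ and $S\ne0$, there are two independent vectors of length $\preccurlyeq Y_1\asymp a_n$. Then $a_{n-1}\preccurlyeq a_n$, and we use part (b). This proves \eqref{eq:S}.

\subsection{The cusps}
The part of $\CR$ with $\rho(\Lambda')>\eta_1Q$ consists of non-separated pairs. By \eqref{eq:S} and Lemma \ref{lem:pairs}, the off-diagonal contributes $\preccurlyeq q^{-\kappa\eta_1}$ there.

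The second bound of the proposition is similar. On $\CZ$ we have $\rho(\Lambda')\geq Q/(2n)+O(1)$, so $\CR\cap\CZ$ consists of non-separated pairs. The function $\CP_{bD}$ is a superposition of terms of absolute value $|\theta(g\gamma)E^\flat(g\varpi_q\gamma)|$. If $k\geq2$, Lemma \ref{lem:E} gives $E^\flat\preccurlyeq \mathbf Bq^{-\kappa}$.

Suppose that $k=1$ and $E^\flat\neq0$. Then the contributing vector $v$ is not in the sublattice. So the non-zero vectors of the sublattice on its line have length at least $q|v|\gg q^{1/n}$, and the short vector from the definition of $\CZ$ lies on another line. Thus $a_{n-1}\preccurlyeq q^{-1/(2n)}$, and Lemma \ref{lem:E}(b) gives $E^\flat\preccurlyeq \mathbf Bq^{-\kappa}$ again. By Lemma \ref{lem:pairs}, the integral over $\CR\cap\CZ$ is $\preccurlyeq q^{-\kappa}$.

\subsection{The bulk}
In the range $\rho(\Lambda')\leq\eta_1Q$ we replace $g$ by $gk\varpi_q^{-1}$ and average over $k\in K_q$. This fixes $\Lambda'$ and averages over its sublattices $\Lambda$. The sum $S(g)$ does not depend on $k$, and even with absolute values it is $\preccurlyeq q^{C\eta_1}$.

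A given primitive vector of $\Lambda'$ lies in $\Lambda$ for a proportion $O(1/q)$ of the $k$. By H\"older's inequality and the second part of Lemma \ref{lem:heckepoints}, we can drop $\flat$ with an error $\preccurlyeq q^{C\eta_1-1/3}$. The first part of that lemma then replaces $\phi$ by $\sum c_\xi\xi(\det g)$, with an error $\preccurlyeq q^{C\eta_1-\kappa}$.

By \eqref{eq:S} and $\Delta\geq e^{(n-1)\rho}$, the function $S$ is integrable on $[G]$, and the range $\rho>\eta_1Q$ contributes $\preccurlyeq q^{-\kappa\eta_1}$. We choose first $\eta_1$ and then $\eta$ so small that all the errors are $O(q^{-\eta})$. The following lemma then completes the proof of Proposition \ref{prop:main}.

\begin{lemma}
For every Dirichlet character $\xi$ we have $\int_{[G]}\xi(\det g)S(g)\dd g=0$.
\end{lemma}
\begin{proof}
The claim is qualitative, so constants in this proof may depend on all the data. For large $\rho$ the case $k=1$ does not contribute.

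Let $n\geq4$. Then $E_1^\abs E_2^\abs\ll\Delta e^{-\kappa\rho}$. At non-critical points this follows from Lemma \ref{lem:E}(a),(c). At critical points $n=4$, and $r=2$ on an interval of length $\gg\rho$. So $\Delta\gg e^{(3+\kappa)\rho}$, and part (a) suffices. Hence we may unfold.

Let $U'$ be the unipotent radical of type $(n-2,2)$, and let $w$ be the transposition of the last two coordinates. The group $G(\IQ)$ acts transitively on pairs of independent rows, with stabilizer $\GL_{n-2}(\IQ)U'(\IQ)$. The integral equals
\[
 \int_{\IR_{>0}\GL_{n-2}(\IQ)U'(\IQ)\backslash G(\IA)}\xi(\det g)\overline{f_1(g\gamma_1)}f_2(wg\gamma_2)\dd g .
\]
The factor $f_1$ is invariant under column $n$ of $U'(\IA)$, and the factor $f_2$ under column $n-1$. So integration over $U'(\IQ)\backslash U'(\IA)$ replaces both theta functions by their constant terms of type $(n-2,1,1)$.

Now translate $g$ on the left by $\diag(y^{1/(n-2)},\dots,y^{1/(n-2)},1,y^{-1})$ with $y>0$. The measure contributes $y^{-n}$. By (i), the two constant terms contribute $y^{(n+1)/4}$ and $y^{(n-1)/4}$. The vector $v$ of $f_1$ becomes $v/y$, so the factor $|v|^{-n/4}$ contributes $y^{n/4}$. The vector $v'$ of $f_2$ is unchanged. The $y$-integral is therefore
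\[
 \int_0^\infty y^{-n/4}\,\overline{\Psi_1(v/(yY_1),\cdot)}\,\frac{\dd y}{y},
\]
which vanishes by \eqref{eq:balanced}.

Let $n=3$. Let $\mathrm{cov}(v,v')$ be the covolume of the intersection of $\Lambda_g$ with the plane of the two vectors. Take a smooth function $k_0$ of compact support that equals $1$ near $0$. Let $S_H$ be the sum $S$ with the additional factor
\[
 k_0\Big(\frac{|v||v'|}{H\,\mathrm{cov}(v,v')}\Big).
\]
At a critical point with large $\rho$, all vectors lie in one plane, of covolume $O(e^{-\kappa\rho})$. So for fixed $H$, critical points contribute only for bounded $\rho$, and we may unfold. The new factor is invariant under $U'(\IA)$ and under the $y$-translation. Hence $\int\xi(\det g)S_H(g)\dd g=0$.

Finally, $S_H$ satisfies \eqref{eq:S} uniformly in $H$. At non-critical points this follows from the absolute bounds. At critical points the plane is fixed, so the new factor is a function of $|v|$ and $|v'|$ with uniformly bounded derivatives. We separate the two variables by Fourier expansion and apply Lemma \ref{lem:E}(d) as before. Dominated convergence as $H\to\infty$ completes the proof.
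\end{proof}

\section{Proof of Theorems \ref{thm:nonvanishing} and \ref{thm:second}}
For the lower bounds we may shrink $\Omega$ so that its boundary has measure zero. We choose $w_0$ so that $\nu_\Omega:=\nu(\Im\mu\in\Omega)>0$. We abbreviate $\sum_{\pi\in\CB^*(q)}\omega(\pi)(\cdots)$ by $\sum^\omega(\cdots)$.

\subsection{The first moment}
\begin{lemma}\label{lem:first}
Let $D$ be a long sum, and let $b,c$ be short. As $q\to\infty$ we have
\begin{align*}
 {\sum}^\omega\, bD\bar c&=\nu_\Omega\,\IE(bD\bar c)+o\big((1+\|bD\|)\|c\|\big),\\
 {\sum}^\omega\,\overline{\epsilon_\pi\gamma_\pi(0)}\,bD\bar c&=o\big((1+\|bD\|)\|c\|\big).
\end{align*}
\end{lemma}
\begin{proof}
Let $h$ be the characteristic function of the conditions on $(\mu,\alpha)$ that define $\CB^*(q)$. Put $\varphi=\sum h(\pi)\langle\CP_c,\varphi_\pi\rangle\varphi_\pi$. By \eqref{eq:weight}, the first sum is $\langle\varphi,\CP_{bD}\rangle$. Up to a negligible error this is $\langle\varphi,1_\CR\CP_{bD}\rangle$. By Lemma \ref{lem:spectrum} and Proposition \ref{prop:main}, we can replace $\varphi$ by $T\CP_c$ with an error $O(\varepsilon(1+\|bD\|)\|c\|)$.

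By Lemma \ref{lem:orth}(b), we have $\rho(\Lambda)<3\eta Q$ on the support of $T\CP_c$. So this support lies in $\CR$. The sequence $bD$ is supported on $|m|\ll q^{n-1+3\eta}$. Parts (a) and (c) of Lemma \ref{lem:orth} therefore give
\[
 \langle T\CP_c,1_\CR\CP_{bD}\rangle=\IE(bD\bar c)\int\hat T\dd\nu=(\nu_\Omega+O(\varepsilon))\IE(bD\bar c).
\]

For the second sum we multiply $h$ by $\overline{\gamma_\pi(0)}$. By Lemma \ref{lem:U} the sum is $\langle\mathbf U^{n-2}\varphi,\CP_{bD}\rangle$. Since $\mathbf U$ is an isometry, we can replace it by $\langle\mathbf U^{n-2}T\CP_c,1_\CR\CP_{bD}\rangle$ with the same error as before.

A pair in the support of $\mathbf U^{n-2}T\CP_c$ is the end of a chain $\Lambda_0\subset\dots\subset\Lambda_{n-1}$ with steps of index $q$, where $(\Lambda_0,\Lambda_1)$ is in the support of $T\CP_c$. By Lemma \ref{lem:orth}(b), the lattice $\Lambda_1\subset\Lambda_{n-2}$ contains a non-zero vector of length $O(q^{\eta/n-1})$. When $\Lambda_{n-1}$ is scaled to covolume one, this length becomes $O(q^{(\eta-1)/n})$. So the support lies in $\CZ$, and the second bound of Proposition \ref{prop:main} applies. Finally, $\varepsilon$ is arbitrary.
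\end{proof}

\subsection{The second moment}
Orthonormality gives $\|D_X\|\ll1$ and $\|D[\upsilon]\|^2\ll_\upsilon Q$. Hence Theorem \ref{thm:afe} and \eqref{eq:largesieve} give $\sum^\omega|L^*(1/2,\pi)|^2\ll Q$, for every $w_0$ and $\Omega$. Finitely many choices of $w_0$ make $\sum|\hat w_0(\mu)|^2\gg1$ on the relevant compact set of parameters. By \eqref{eq:weight}, this proves the upper bound in Theorem \ref{thm:second}.

For the lower bound we follow Rudnick and Soundararajan \cite{RS05}. Let
\[
 c=\sum_{\substack{m\text{ odd}\\ |m|\leq q^{\eta/(2n)}}}\frac{A(m^2)}{|m|^{1/2}} .
\]
Both $c$ and $\bar c$ are short, and $\IE(D[\upsilon_0]\bar c)=\|c\|^2\asymp Q$. Lemma \ref{lem:orth} and Bessel's inequality give $\sum^\omega|c|^2\ll Q$. We insert Theorem \ref{thm:afe} and apply Lemma \ref{lem:first} with $b=1$, using $c$ in its first formula and $\bar c$ in its second. This gives
\[
 \Big|{\sum}^\omega L^*(1/2,\pi)\overline{c(\pi)}\Big|\gg Q .
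\]
The Cauchy--Schwarz inequality completes the proof of Theorem \ref{thm:second}.\qed

\subsection{The mollifier}
Fix a smooth function $\upsilon_1$ with support in $|x|\leq\eta/(2n)$ and $\upsilon_1(0)=1$. With the M\"obius function $\mu$, put
\[
 M=\sum_{\ell\text{ odd}}\frac{\mu(\ell)A(\ell^2,1,\dots,1)}{\ell^{1/2}}\upsilon_1\Big(\frac{\log\ell}{Q}\Big).
\]
Both $M$ and $\bar M$ are short.

\begin{lemma}\label{lem:mollifier}
For fixed $\upsilon$ and $1\ll X\leq X_0$ we have
\[
 \|MD[\upsilon]\|\ll1,\qquad\|MD_X\|\ll Q^2,\qquad\IE(MD[\upsilon])=\frac{\upsilon(0)}{\zeta^{(2)}(n/2)}+o(1).
\]
\end{lemma}
\begin{proof}
For $\Re z=\Re w=1/Q$ consider the random Euler product
\[
 \Pi(z,w)=\sum_{m\text{ odd}}\frac{A(m^2)}{|m|^{1/2+z}}\prod_{p\nmid2q}\Big(1-\frac{A_p}{p^{1/2+w}}\Big),\qquad A_p=A(p^2,1,\dots,1).
\]
Its factor at $p\nmid 2q$ is
\[
 1+\frac{A_p(p^{-z}-p^{-w})}{p^{1/2}}+\frac{B_p}p+O(p^{-3/2}),
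\]
where $B_p$ is a bounded linear combination of $A(p^4,1,\dots,1)$, $A(1,p^2,1,\dots,1)$ and $A_p^2$. All three have mean zero. For $A_p^2$ this holds because $\overline{A_p}=A(1,\dots,1,p^2)$ and $n\geq3$. The factor at $q$ is $1+O(q^{-1/2})$.

By independence, the product converges in mean square, and
\[
 \|\Pi(z,w)\|^2\ll\exp\Big(\sum_p\frac{|p^{-z}-p^{-w}|^2}{p}\Big)\ll H^4,\qquad H=1+|z-w|Q .
\]
Indeed, the primes $p\leq q^{1/H}$ contribute $O(1)$ to the sum, and the others at most $4\log H+O(1)$. Orthonormality also gives
\[
 \IE\,\Pi(z,w)=\zeta^{(2q)}\big(\tfrac n2+(n-1)z+w\big)^{-1}.
\]

Changing $\upsilon$ on $(-\infty,-1]$, we may assume that it has compact support. Write $\upsilon(x)=\int\hat\upsilon(t)e^{-(1+it)x}\dd t$ with a Schwartz function $\hat\upsilon$, and similarly for $\upsilon_1$. Then
\[
 MD[\upsilon]=\iint\hat\upsilon(t)\hat\upsilon_1(t')\tilde V(z)\Pi(z,w)\dd t\dd t',\qquad z=\frac{1+it}{Q},\quad w=\frac{1+it'}{Q}.
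\]
The first claim follows from Minkowski's inequality, and the third from dominated convergence. For the second we apply Mellin inversion to $V$ on $\Re z=1/Q$ and use the same bound for $\Pi$.
\end{proof}

Note that $\|\bar MD\|=\|MD\|$. Theorem \ref{thm:afe}, \eqref{eq:largesieve} and Lemma \ref{lem:mollifier} give
\[
 {\sum}^\omega|M(\pi)\mathcal E(\pi)|^2\ll Q^{-2},\qquad{\sum}^\omega|M(\pi)L^*(1/2,\pi)|^2\ll1 .
\]
We apply Lemma \ref{lem:first} with $c=1$, using $b=M$ in its first formula and $b=\bar M$ in its second. This gives
\[
 {\sum}^\omega M(\pi)L^*(1/2,\pi)=\nu_\Omega+o(1).
\]
By the Cauchy--Schwarz inequality there is $c_0>0$ such that, for large $q$,
\begin{equation}\label{eq:harmonic}
 \sum_{\substack{\pi\in\CB^*(q)\\L(1/2,\pi,\sym^2)\neq0}}\omega(\pi)\geq c_0 .
\end{equation}

\subsection{Removing the harmonic weights}
We show that $L(1,\pi,\Ad)\gg1$ outside a set of $\omega$-mass at most $c_0/2$. Write $A_\pi(\ell)=A_\pi(\ell,1,\dots,1)$.

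The Dirichlet coefficients of $L(s,\pi\times\tilde\pi)$ are non-negative, and equal $|A_\pi(\ell)|^2$ for squarefree $\ell$ coprime to $q$. We shift the contour in smooth dyadic sums of these coefficients to $\Re s=1/2$, where the $L$-function is polynomially bounded in $q$ and $s$. This gives a constant $B=B(n)$ such that, for every fixed $B'>B$,
\begin{equation}\label{eq:RS}
 \sum_{\substack{q^B\leq\ell\leq q^{B'}\\q\nmid\ell}}\frac{\mu^2(\ell)|A_\pi(\ell)|^2}{\ell}\ll_{B'}L(1,\pi,\Ad)\,Q+1 .
\end{equation}

Put $y=q^{1/(4n)}$, fix an integer $J\geq4nB$, and let $z$ be a large constant. Let $\mathcal D_0$ be the set of squarefree $d\leq y$ without prime factors up to $z$. For $1\leq i\leq J$, let $\mathcal D_i$ be the set of primes in $(y^{1+(i-1)/J},y^{1+i/J}]$. Put
\[
 S_i=\sum_{d\in\mathcal D_i}\frac{|A(d)|^2}d .
\]
Then $\IE S_0\asymp_zQ$ and $\IE S_i\asymp1$ for $i\geq1$. Since $\IE|A(p)|^4=2$, we have $\IE|A(d)A(d')|^2=\sum_{e\mid(d,d')}1$ for squarefree $d,d'$. Hence
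\[
 \|S_0-\IE S_0\|^2\leq(\IE S_0)^2\sum_{e>z}e^{-2},\qquad\|S_i-\IE S_i\|^2=o(1)\quad(i\geq1).
\]

These sequences are supported on $|m|\leq q^{1/2}$. So Lemma \ref{lem:orth} and Bessel's inequality give
\[
 {\sum}^\omega|S_i(\pi)-\IE S_i|^2\leq\|w_0\|^2\|S_i-\IE S_i\|^2 .
\]
By Chebyshev's inequality, we have $S_i(\pi)\geq\frac12\IE S_i$ for all $i$ outside a set of $\omega$-mass $O(1/z)+o(1)$. We fix $z$ so that this mass is at most $c_0/2$.

For the remaining $\pi$ we have $\prod_iS_i(\pi)\gg Q$. This product is at most the left side of \eqref{eq:RS} with $B'=(2J+1)/(4n)$. Hence $L(1,\pi,\Ad)\gg1$, and $\omega(\pi)\ll q^{1-n}$ by \eqref{eq:weight}. It now follows from \eqref{eq:harmonic} that $\gg q^{n-1}$ forms in $\CB(q)$ have a non-zero central value.

It remains to bound the size of the family. The $\varphi_\pi$ give linearly independent spherical cusp forms with bounded spectral parameter on a congruence subgroup of $\SL_n(\IZ)$ of index $2\iota$. The congruence subgroups of $\SL_n(\IZ)$ have the limit multiplicity property \cite{FL18}. So the number of such forms is at most a constant times the index, and $\#\CB(q)\ll q^{n-1}$. This completes the proof of Theorem \ref{thm:nonvanishing}.\qed

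\end{document}
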